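\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\RT}{RT}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\fo}{\mathfrak o}

\begin{document}
\title{Quantum $\mathfrak{sl}_n$ invariants of fibered $3$-manifolds and hyperbolic volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Turaev--Viro invariants associated with quantum $\mathfrak{sl}_n$ of a fibered hyperbolic $3$-manifold, closed or cusped, grow at most at the rate given by $(n^3-n)/6$ times the volume. This holds for every $n$, and it is the upper half of the volume conjecture in every rank for these manifolds. The same bound holds for the colored $\mathfrak{sl}_n$ invariants of fibered links and for the eigenvalues of pseudo-Anosov classes in quantum representations. The proof transfers the invariant to a finite cover which can be built from nearly the least possible number of flips. It then estimates each flip by a product of cyclic quantum dilogarithms.
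\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Suzuki \cite{Suz} rebuilt the universal quantum invariant of a Drinfeld double by placing a solution of the pentagon relation in each tetrahedron of an ideal triangulation. Her aim was to connect quantum invariants with global properties of $3$-manifolds. The best known connection of this kind is conjectural: quantum invariants should grow at a rate given by the hyperbolic volume \cite{Kas,MM,CY}. In this paper we use the point of view of one pentagon solution per tetrahedron to prove the upper bound for fibered manifolds, in all ranks.

\subsection{Quantum invariants and volume}

Fix integers $n\ge2$ and $a\ge1$. Let $\ell>n$ range over the integers coprime to $2an$, and put
\[
\zeta=e^{2\pi ia/\ell},\qquad D_n=\frac{n^3-n}{6}.
\]
Let $\TV_\ell$ be the Turaev--Viro invariant of the modular $PSU(n)$ category defined by $U_q(\mathfrak{sl}_n)$ at $q^2=\zeta$. For $n=a=2$ it is the invariant in the conjecture of Chen and Yang \cite{CY}. A \emph{hyperbolic manifold} will mean a compact, connected, oriented $3$-manifold whose interior has a complete hyperbolic metric of finite volume.

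\begin{theorem}\label{main}
If a hyperbolic manifold $M$ fibers over the circle, then
\begin{equation}\label{bound}
\limsup_{\ell\to\infty}\frac{\pi a}{\ell}\log|\TV_\ell(M)|\le D_n\Vol(M).
\end{equation}
The same holds if $\pi_1M$ is RFRS in the sense of Agol \cite{Agol}.
\end{theorem}

The right side is the volume of the composite of the holonomy with the irreducible $n$-dimensional representation of $SL_2$ \cite{GTZ}. It is the largest volume of any representation of $\pi_1M$ in $PSL_n(\mathbb C)$ \cite{BBI}. Thus it is the rate that complex Chern--Simons theory suggests.

\begin{corollary}\label{cor}
\begin{enumerate}
\item Let $L\subset S^3$ be a fibered hyperbolic link. Let $J_\ell(L)$ be the largest modulus of its $\mathfrak{sl}_n$ invariants at $q^2=\zeta$, over all colorings by simple objects of the $PSU(n)$ category. Then
\[
\limsup_{\ell\to\infty}\frac{2\pi a}{\ell}\log J_\ell(L)\le D_n\Vol(S^3\setminus L).
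\]
\item Let $\varphi$ be a pseudo-Anosov class of a closed surface, with mapping torus $M_\varphi$. Let $r_\ell(\varphi)$ be its spectral radius in the $PSU(n)$ quantum representation. Then
\[
\limsup_{\ell\to\infty}\frac{2\pi a}{\ell}\log r_\ell(\varphi)\le D_n\Vol(M_\varphi).
\]
\item For any closed oriented $3$-manifold $M$ and any fibered hyperbolic link $L\subset M$, the left side of \eqref{bound} is at most $D_n\Vol(M\setminus L)$.
\end{enumerate}
\end{corollary}

For $n=a=2$, Detcherry and Kalfagianni \cite{DK} bounded the growth by a large universal multiple of the Gromov norm. The exact rate has been computed for special families, such as the figure-eight knot \cite{DKY} and fundamental shadow links \cite{BDKY}. The first of these shows that the constant in \eqref{bound} cannot be lowered for $n=a=2$. In higher rank, Garoufalidis and L\^e \cite{GL} gave bounds in terms of the crossing number, and Chen, Liu and Zhu \cite{CLZ} formulated a volume conjecture for symmetric colors. We know of no earlier bound by the volume for $n\ge3$.

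Theorem \ref{main} falls short of the volume conjecture. We prove no lower bound, we do not show that the constant is attained for $n\ge 3$, and we do not obtain \eqref{bound} for all hyperbolic manifolds.

\subsection{One pentagon solution per tetrahedron}

Let $v_3$ be the volume of the regular ideal tetrahedron. A flip of a triangulated surface attaches one tetrahedron. In the quantum theory of Fock and Goncharov, it is a product of $D_n$ quantum dilogarithms \cite{FG,FK}. At the root $\zeta$, each of these distorts norms by a factor of about $\exp(\ell v_3/\pi a)$. So one expects \eqref{bound} for a manifold built from $\Vol(M)/v_3$ flips. Three steps turn this into a proof.

First, we compare the dilogarithms with the Reshetikhin--Turaev theory. We show that every eigenvalue of a product of curve operators in that theory occurs in a cyclic representation of the Fock--Goncharov algebra. For $n=2$, the representations go back to Bonahon and Liu \cite{BL}, and Bonahon and Wong \cite{BW} showed that the Reshetikhin--Turaev representation lies over the trivial character.

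Second, we show that suitable finite covers can be built from nearly $\Vol/v_3$ flips. This uses Bowen's periodic approximation of invariant measures for free groups \cite{Bow}. The idea of transporting an efficient decomposition from one lattice to another is taken from the work of Frigerio, L\"oh, Pagliantini and Sauer \cite{FLPS} on integral simplicial volume.

Third, we show that the invariant of a manifold is controlled by the invariants of such covers. This step uses the Kempf--Ness theorem, which was applied to tensor networks in \cite{AMN}. It works for covers pulled back from a free group, and this is where we need the fibration.

\subsection{Organization of this paper}

Section \ref{covers} proves the covering inequality. Section \ref{skein} treats cyclic representations of skein algebras. Section \ref{layered} defines layered diagrams and bounds the invariants in terms of them. Section \ref{efficient} constructs layered diagrams with few flips. Section \ref{proofs} proves the results above.

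\section{Quantum invariants and finite covers}\label{covers}

The letter $C$ denotes constants which do not depend on $\ell$, on colors, or on a varying finite cover. Covers may be disconnected, and they have constant degree.

\subsection{Decorated manifolds}

Let $\hat q$ be the $\ell$th root of unity with $\hat q^{4n^2}=\zeta$, and put $q=\hat q^{2n^2}$. Let $\cC$ be the semisimplified category of tilting $U_q(\mathfrak{sl}_n)$-modules with weights in the root lattice. It is modular \cite{Le}. Its simple objects, the \emph{colors}, are given by certain partitions $\lambda$ with fewer than $n$ rows, with $\lambda_1<\ell$ and $n\mid|\lambda|$. Put
\[
\cD^2=\sum_\lambda\dim_q(\lambda)^2,\qquad \omega=\cD^{-1}\sum_\lambda\dim_q(\lambda)\,\lambda.
\]
By the Weyl formulas, the number of colors, their classical and quantum dimensions, and $|\cD|^{\pm1}$ are at most $\ell^C$.

We write $\RT$ for the Reshetikhin--Turaev TQFT, normalized by $\RT(S^3)=\cD^{-1}$, and $\cV(\Sigma)$ for its state spaces \cite{Tur}. Its anomaly is a root of unity, so it disappears when we take absolute values. We normalize $\TV_\ell$ by $|\TV_\ell(M)|=|\RT(DM)|$, where $DM$ is the double \cite{Tur,Rob}. Other usual normalizations differ from this by a fixed power of $\cD$.

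A \emph{decorated manifold} $(P,\beta)$ is a compact oriented $3$-manifold $P$ with an oriented multicurve $\beta\subset\partial P$. We regard $\beta$ as a link in $DP$ with the surface framing. For a coloring $c$ of $\beta$, put
\[
\langle P,\beta;c\rangle=|\RT(DP,\beta_c)|,\qquad
g_\ell(P,\beta)=\sup\,\langle P',\beta';c\rangle^{1/d}.
\]
The supremum is over all finite covers $P'\to P$, of any degree $d$, and all colorings $c$ of the preimage $\beta'$. In particular $|\TV_\ell(M)|\le g_\ell(M):=g_\ell(M,\emptyset)$.

Attaching a $2$-handle to $P$ along a curve $\gamma$ performs surgery on $\gamma\subset DP$. So it has the same effect on $\langle\ \rangle$ as coloring $\gamma$ by $\omega$. Attaching a $3$-handle divides $\langle\ \rangle$ by $|\cD|$. Expanding $\omega$ on every lift of $\gamma$ gives the following.

\begin{lemma}\label{drill}
Suppose $(P^+,\beta)$ is obtained from $(P,\beta)$ by attaching $2$-handles along a multicurve $\gamma$, and then $3$-handles. Then $g_\ell(P^+,\beta)\le\ell^Cg_\ell(P,\beta\cup\gamma)$. \qed
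\end{lemma}

\subsection{Tensor networks}

Let $F$ be the free group on $x_1,\dots,x_r$. Let $V=V_1\otimes\dots\otimes V_r$ be a tensor product of finite dimensional Hilbert spaces, and let $T\in\End(V)$. For a finite $F$-set $U$, take a copy $T_u$ of $T$ for each $u\in U$. Join the $i$th output of $T_u$ to the $i$th input of $T_{x_iu}$, and let $Z_T(U)\in\mathbb C$ be the contraction.

\begin{lemma}\label{KN}
For every nonempty finite $F$-set $U_0$,
\[
\sup_U|Z_T(U)|^{1/|U|}\ge\frac{|\Tr T|}{\dim V},
\]
where $U$ ranges over the finite $F$-sets which map to $U_0$ with fibers of constant size.
\end{lemma}

\begin{proof}
We use the Hilbert--Schmidt norm. The group $\prod GL(V_i)$ acts on $T$ by conjugation and preserves every $Z_T(U)$. So we may replace $T$ by a vector of minimal norm in its orbit closure. The moment map then vanishes \cite{KN}. This means that $TT^*$ and $T^*T$ have the same partial trace on each $V_i$.

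Consider the network for $U_0$, and regard each wire as a separate copy $V_{i,u}$ of $V_i$. Before contraction, the network is an element $T_0$ of $\bigotimes_{i,u}\End(V_{i,u})$, of norm $\|T\|^{|U_0|}$. The two ends of each wire have the same partial trace, so the moment map of $G=\prod GL(V_{i,u})$ vanishes at $T_0$. Hence $T_0$ has minimal norm in its $G$-orbit. Let $A_m$ be the orthogonal projection of $T_0^{\otimes m}$ to the $G$-invariants. The theorem of Franks and Walter \cite{FW} gives
\[
\limsup_{m\to\infty}\|A_m\|^{1/m}=\|T_0\|.
\]

By Schur--Weyl duality, the invariants are spanned by the operators $\sigma\in(S_m)^{r|U_0|}$ which permute the $m$ copies of each wire. Thus $\Tr(\sigma A_m)=\Tr(\sigma T_0^{\otimes m})$. This number is $Z_T(U)$ for an $F$-set $U$ of degree $m$ over $U_0$.

Write $A_m=\bigoplus_\mu 1\otimes A_\mu$. Here $A_\mu$ acts on an irreducible representation of $(S_m)^{r|U_0|}$, of dimension $d_\mu$, which occurs with multiplicity $m_\mu\ge1$. By Schur orthogonality, the mean of $|\Tr(\sigma A_m)|^2$ over $\sigma$ is
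\[
\sum_\mu\frac{m_\mu^2}{d_\mu}\|A_\mu\|^2\ \ge\ (\dim V)^{-m|U_0|}\,\|A_m\|^2.
\]
So the supremum is at least $\|T\|/\sqrt{\dim V}$. Finally, $|\Tr T|\le\|T\|\sqrt{\dim V}$.
\end{proof}

\subsection{The covering inequality}

\begin{proposition}\label{cover}
Let $P$ be connected, and let $\theta\colon\pi_1P\to F$ be a homomorphism to a finitely generated free group. Let $\hat P\to P$ be the cover defined by a finite $F$-set $U_0$. Then
\[
g_\ell(P,\beta)^{|U_0|}\le\ell^C\,g_\ell(\hat P,\hat\beta).
\]
\end{proposition}

\begin{proof}
Write $P$ as a handlebody $H_0$, with $\beta\subset\partial H_0$, together with $2$-handles along a multicurve $\gamma$ and $h$ three-handles. Cut $H_0$ into balls along disks. The doubles of these disks are spheres in $DH_0$, which meet $\beta\cup\gamma$ in finitely many points. To each disk attach the direct sum, over all colorings of these points, of the state spaces of the marked sphere. This space has dimension at most $\ell^C$.

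Let $P'\to P$ have degree $d$, and let $c$ color $\beta'$. By the gluing axiom, $|\cD|^{hd}\langle P',\beta';c\rangle$ is the modulus of the contraction of a tensor network. The network has one tensor for each ball and one wire for each disk of the lifted handlebody. We put the coefficients of $\omega$ on one arc of each lift of $\gamma$. These curves lift with degree one to any further cover of $P'$. Hence the lifted network computes the invariant of that cover, with the lifted coloring.

Represent $\theta$ by labelling the disks of $H_0$ with words in the $x_i$, and lift the labels. Subdivide the wires, inserting identity tensors, so that each wire is labelled by $1$ or, in one of its two directions, by some $x_i$. Contract the wires labelled $1$. Let $V_i$ be the tensor product of the spaces on the wires labelled $x_i$, dualized when necessary. We obtain $T\in\End(V)$ with $\dim V\le\ell^{Cd}$.

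For an $F$-set $U$, the modulus of $Z_T(U)$ is $|\cD|^{hd|U|}$ times the invariant of the cover of $P'$ defined by $U$. If $U$ has constant degree over $U_0$, this manifold covers $\hat P$ with degree $d|U|/|U_0|$. Lemma \ref{KN} therefore gives
\[
g_\ell(\hat P,\hat\beta)^{d/|U_0|}\ge\ell^{-Cd}\langle P',\beta';c\rangle.
\]
Take $d$th roots and then the supremum over $(P',c)$.
\end{proof}

In particular, the proposition applies to every finite cover of a handlebody.

\section{Skein algebras and cyclic representations}\label{skein}

Let $\Sigma$ be a closed, connected, oriented surface, and let $\Delta$ be a triangulation in which each triangle has three distinct vertices. Let $\Sigma^\circ$ be the complement of the vertices.

\subsection{The quantum trace}

We write $\cS$ for the stated $SL_n$ skein algebra at $\hat q$, and $\cS_1$ for the same algebra at $\hat q=1$. We use the following known results.

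\smallskip
\noindent(S1) \emph{Cutting} \cite{LS}. There is an algebra map $\Theta\colon\cS(\Sigma^\circ)\to\bigotimes_t\cS(t)$, where $t$ runs over the triangles. The algebra of a bigon is $\cO=\cO_q(SL_n)$. Cutting off a bigon along a side of $t$ makes $\cS(t)$ an $\cO$-comodule algebra. On the image of $\Theta$, the two coactions at an edge agree. Two corners of $t$ give algebra maps $j_1,j_2\colon\cO\to\cS(t)$, and $x\otimes y\mapsto j_1(x)j_2(y)$ is a linear bijection. A stated web in a ball with one marking evaluates to a matrix entry of its Reshetikhin--Turaev operator.

\smallskip
\noindent(S2) \emph{Frobenius} \cite{Wang,KLW}. For triangles and bigons there is a central embedding $\Phi\colon\cS_1\to\cS$, which commutes with cutting. Its values are transparent: they can be passed through any web, and their heights at the boundary do not matter. The algebra $\cO$ is finite projective over the central Hopf subalgebra $\cO_0=\Phi(\cO(SL_n))$ \cite{DL}. The quotient Hopf algebra $\fo$ is dual to the small quantum group. Its simple modules are the characters given by diagonal matrices whose entries are $\ell$th roots of unity.

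\smallskip
\noindent(S3) \emph{Quantum trace} \cite{LY}. There are algebra maps from $\cS(t)$ and $\cS(\Sigma^\circ)$ to the $n$th root versions of the Fock--Goncharov quantum tori, compatible with $\Theta$. At $\hat q=1$ they give the Fock--Goncharov formulas for traces of monodromies. A stated corner arc goes to a sum of boundedly many Weyl-ordered monomials $x^{\mathbf k}$. Their exponents on a side of $t$ determine linearly the weight of the state on that side; this remains true modulo $\ell$, since $\ell$ is coprime to $n$. The quantum trace takes $\Phi$ to the map $x^{\mathbf k}\mapsto x^{\ell\mathbf k}$ \cite{KLW}.

\smallskip
\noindent(S4) \emph{Flips} \cite{KW}. The quantum traces before and after a flip are related by $D_n$ quantum mutations. This is proved in \cite{KW} for a quadrilateral, and it holds for $\Sigma^\circ$ by cutting the quadrilateral out. A mutation is a monomial isomorphism followed by the substitution
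\begin{equation}\label{mut}
x^{\mathbf k}\longmapsto x^{\mathbf k}\prod_{j=1}^{|m|}\bigl(1+q^{(2j-1)\operatorname{sgn}m}X\bigr)^{\operatorname{sgn}m},
\qquad Xx^{\mathbf k}=q^{2m}x^{\mathbf k}X.
\end{equation}
Here $X$ is the cluster variable being mutated. The mutation is defined on a subtorus in which the numbers $m$ are integers.

\subsection{Cyclic representations}

Call a representation of a quantum torus \emph{cyclic} if it has the form $x^{\mathbf k}\mapsto u(\mathbf k)W_{\mathbf k}$ on a finite dimensional Hilbert space. Here $u$ is a homomorphism from the lattice of exponents to $\mathbb C^\times$, and the $W_{\mathbf k}$ are unitary with $W_{\mathbf k}^\ell=1$. We call $z=u^\ell$ the \emph{point} of the representation.

Choose a generic flag in $\mathbb C^n$ for each vertex of $\Sigma$. The trivial local system with these flags has Fock--Goncharov coordinates for $\Delta$. Choose $n$th roots of them, and factor each edge coordinate between the two adjacent triangles. This gives a point $z_t$ for each triangle.

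Let $W_t$ be the regular representation of the quantum torus of $t$ modulo the relations $x^{\ell\mathbf k}=z_t(\mathbf k)$. It is cyclic. The tensor product of the $W_t$ gives a cyclic representation for $\Delta$, and hence a representation $\pi$ of $\cS(\Sigma^\circ)$.

We use the same construction on all finite covers of $\Sigma$, with lifted data. The points then take finitely many values, independent of $\ell$ and of the cover. Consequently the constants $C$ below are the same for all covers.

A simple closed curve with color $\lambda$ defines an element of $\cS(\Sigma^\circ)$, as follows. Write $\lambda$ as a polynomial in the exterior powers $\Lambda^k$ of the standard module, and thread this polynomial along the curve. We call such an element a \emph{colored curve}. On $\cV(\Sigma)$ it acts as the usual curve operator.

\begin{lemma}\label{curve}
There is a constant $c_n$, depending only on $n$, with the following property. Consider a lift of a fixed simple closed curve to a finite cover, and suppose that it crosses the edges $m\ge1$ times. In any cyclic representation at a lifted point, its norm with any color is at most $\exp((c_n\ell+C)m)$.
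\end{lemma}

\begin{proof}
First color the curve by $\Lambda^k$. This gives $k$ parallel strands with one antisymmetrizer. Since $q^2\to1$, the antisymmetrizer is a combination of braids with bounded coefficients. Cutting into triangles gives at most $n^{km}$ states.

Each triangle contains boundedly many arcs. So at most $Cm$ exchanges of heights write each term as a product of stated arcs, once the boundedly many crossings in the braid have been resolved. In a height exchange relation, one coefficient has modulus $1$ and the at most $n$ others have modulus $|q-q^{-1}|\le C/\ell$. By (S3), each stated arc is a sum of monomials whose number is bounded in terms of $n$. A monomial of degree at most $Cm$ has norm at most $e^{Cm/\ell}$. Thus the norm is at most $\exp((c+C/\ell)m)$, where $c$ depends only on $n$.

The dual Jacobi--Trudi formula writes $\lambda$ as a determinant of size $\lambda_1<\ell$ in the $\Lambda^k$. Each row has at most $n+1$ nonzero entries. So there are at most $(n+1)^\ell$ terms, each with at most $\ell$ factors.
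\end{proof}

\begin{lemma}\label{flip}
Let $\Delta'$ be obtained from $\Delta$ by a flip in a quadrilateral with four distinct vertices. Let $\rho$ be a representation of $\cS(\Sigma^\circ)$ that comes from a cyclic representation for $\Delta$ at the point given by the flags. Then $\rho=\Lambda\rho'\Lambda^{-1}$, where $\rho'$ comes from a cyclic representation for $\Delta'$ at the point given by the flags, and
\[
\|\Lambda\|\,\|\Lambda^{-1}\|\le\ell^C\exp\Bigl(\frac{D_nv_3\,\ell}{\pi a}\Bigr).
\]
\end{lemma}

\begin{proof}
A monomial isomorphism preserves cyclic representations, so consider the substitution \eqref{mut}. The variable $X$ acts as $uW$, with $W$ unitary and $W^\ell=1$. The number $u^\ell$ is the value of a classical cluster variable on the four flags. By genericity it is not $0$ or $-1$.

Choose $\kappa$ with $\kappa^\ell=1+u^\ell$. Since $\ell$ is odd, there is a nowhere vanishing function $\Psi$ on the $\ell$th roots of unity with
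\[
\Psi(\zeta w)=\kappa^{-1}(1+quw)\Psi(w).
\]
This is the cyclic quantum dilogarithm of \cite{FK}. Conjugation by $\Psi(W)$ performs \eqref{mut}, up to the factor $\kappa^{-m}$. That factor is a character of the lattice. Absorbing it gives a cyclic representation whose point is the classical mutation of the old point. All denominators in \eqref{mut} act invertibly, so the successive mutations can be composed.

It remains to bound $\max|\Psi|/\min|\Psi|$. The numbers $|u|^{\pm\ell}$ and $|\kappa|^{\pm\ell}$ are bounded, and $|1+quw|\ge1/(C\ell)$. The logarithm of a ratio of two values of $|\Psi|$ is therefore, up to a bounded error, a sum of at most $\ell$ terms $\log|1-re^{i\theta}|$. Here $r=\min(|u|,|u|^{-1})$, and $\theta$ advances in steps of $2\pi a/\ell$.

The summand is monotone on each of at most $2a+2$ intervals. Comparing with an integral, the sum is at most
\[
\frac{\ell}{2\pi a}\int_{\theta_0}^{\theta_1}\log|1-re^{i\theta}|\,d\theta+C\log\ell
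\ \le\ \frac{\ell}{2\pi a}\cdot2v_3+C\log\ell.
\]
Indeed, a primitive of the integrand is $-\operatorname{Im}\operatorname{Li}_2(re^{i\theta})$, and the maximum of $|\operatorname{Im}\operatorname{Li}_2|$ on the unit disk is $v_3$. Multiplying over the $D_n$ mutations proves the lemma.
\end{proof}

\subsection{Comparison with the Reshetikhin--Turaev theory}

\begin{proposition}\label{spec}
Let $x$ be a linear combination of products of colored curves. Every eigenvalue of $x$ on $\cV(\Sigma)$ is an eigenvalue of $\pi(x)$.
\end{proposition}

\begin{proof}
Let $\chi=(\chi_t)$ be a family of characters of the central subalgebras $\Phi(\cS_1(t))$. Let $B_t$ be the quotient of $\cS(t)$ by $\chi_t$. It is finite dimensional. Write $\Sp(\chi)$ for the spectrum of $\Theta(x)$ in $\bigotimes_tB_t$.

The family $\chi$ is an $SL_n$-connection on the dual graph of $\Delta$. Its values on closed curves give a character of $\cS_1(\Sigma^\circ)$, that is, a point of the $SL_n$ character variety. (For even $n$, fix a spin structure to make this identification.) Call $\chi$ \emph{central} if this point is a representation with values in the center of $SL_n$.

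\smallskip
\noindent\textbf{Step 1. The set $\Sp(\chi)$ is the same for all central $\chi$.}

Given $g\in SL_n$, choose a nonzero finite dimensional $\cO$-module $Y$ on which $\cO_0$ acts by evaluation at $g$. Given modules over the $B_t$, insert $Y\otimes Y^*$ at an edge using the coaction. Since $Y\otimes Y^*$ contains the trivial module, no eigenvalue of $\Theta(x)$ is lost. By (S1), we can assign $Y$ to the triangle on one side of the edge and $Y^*$ to the triangle on the other. This changes $\chi$ by the gauge transformation $g$. Doing the same with $g^{-1}$ shows that $\Sp(\chi)$ is gauge invariant.

By (S1) and (S2), $\cS(t)$ is finite projective over $\Phi(\cS_1(t))$. So the characteristic polynomial of $\Theta(x)$ on the regular representation depends regularly on $\chi$. Its set of roots is constant on each gauge orbit, and these orbits are connected. Hence its coefficients are gauge invariant functions. Such functions are generated by traces of closed curves \cite{Pro}, so $\Sp(\chi)$ depends only on the point of the character variety.

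Finally, insert at one edge the one dimensional $\cO$-module given by a central element of $SL_n$. This does not change $x$, because $n$ divides $|\lambda|$ for every color. As $\ell$ is coprime to $n$, these insertions realize all twists of $\chi$ by $H^1(\Sigma^\circ;\mu_n)$. This proves Step 1. Call the common set $\Sp_0$.

\smallskip
\noindent\textbf{Step 2. The set $\Sp_0$ is contained in the spectrum of $\pi(x)$.}

By (S3), $W_t$ is a module over $B_t$ for some $\chi_t$. The family $\chi$ is central, since the flags were chosen on the trivial local system.

The corners $j_1$ and $j_2$ share one side of $t$. Use the other two sides to make $B_t$ an $\fo\otimes\fo$-comodule algebra. The annihilator $I$ of the module $W_t\otimes\fo\otimes\fo$ is a proper ideal and a subcomodule.

Write $B_t=B^1B^2$, where $B^i$ is the image of $j_i$. Each $B^i$ is a fiber of $\cO$ over $\cO_0$. So it is an $\fo$-Galois object for the $i$th coaction, and the other coaction is trivial on it. The structure theorem for Hopf modules \cite{Sch} gives $I=B^1(I\cap B^2)$. Applied to $B^2$, it shows that $I\cap B^2$ is generated by scalars. Thus $I=0$.

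Every simple $B_t$-module is therefore a composition factor of $W_t\otimes\fo\otimes\fo$. It is then a composition factor of a twist of $W_t$ by two characters of $\fo$. By (S2) and (S3), such a twist multiplies the generators of the quantum torus by $\ell$th roots of unity. This does not change the regular representation $W_t$ up to isomorphism. So every simple $B_t$-module is a composition factor of $W_t$, which proves Step 2.

\smallskip
\noindent\textbf{Step 3. The eigenvalues on $\cV(\Sigma)$ lie in $\Sp_0$.}

Embed $\Sigma$ in $S^3$ as a Heegaard surface. The space $\cV(\Sigma)$ and its dual are spanned by ribbon graphs in the two handlebodies, which we may take to be webs. So the matrix coefficients of a polynomial $y$ in $x$ are combinations of evaluations of $y\cup L$ in $S^3$, where $L$ is a web disjoint from $\Sigma$.

Regard $\Sigma^\circ$ as a union of triangles and bands. Isotope it so that the triangles lie side by side in one half of $S^3$, while the bands and $L$ lie in the other half. By (S1), the evaluation is then obtained in two stages. We cut $y$ into triangles and bigons, and we apply a functional $\bigl(\bigotimes_t\phi_t\bigr)\otimes\phi_L$. Each factor evaluates stated webs in a ball.

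By transparency, $\phi_t(\Phi(f)b)=\phi_t(\Phi(f))\phi_t(b)$. Similarly, $\phi_L$ is linear over the Frobenius subalgebra of the bigons, with respect to a character that does not depend on $L$. Thus all these functionals factor through a single finite dimensional quotient algebra.

Absorb each bigon into an adjacent triangle, using the coaction. Modules over the quotient then become modules for a family $\chi$. The value of $\chi$ on a closed curve is its evaluation in $S^3$ at $\hat q=1$, which is $\pm n$. So $\chi$ is central. Some nonzero polynomial $p$ with all roots in $\Sp_0$ therefore annihilates the image of $x$ in the quotient. It follows that $p(x)=0$ on $\cV(\Sigma)$.
\end{proof}

\section{Layered diagrams}\label{layered}

A \emph{layered diagram} of a decorated manifold $(P,\beta)$ consists of the following data.
\begin{enumerate}
\item A disjoint union $W$ of handlebodies, with boundary $\Sigma$, and a multicurve $\alpha\subset\Sigma$ bounding disks which cut $W$ into balls.
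\item A multicurve $\beta\sqcup\gamma\subset\Sigma$, such that $(P,\beta)$ is obtained from $(W,\beta)$ by attaching $2$-handles along $\gamma$ and then $3$-handles.
\item Triangulations $\Delta_0,\dots,\Delta_f$ of $\Sigma$, each obtained from the previous one by a flip. Every triangle, and every flipped quadrilateral, has distinct vertices.
\end{enumerate}
All curves avoid the vertices. The \emph{length} $s$ of the diagram is the number of crossings of $\alpha$ with the edges of $\Delta_0$, plus the number of crossings of $\beta\cup\gamma$ with the edges of $\Delta_f$. We arrange that each curve contributes at least one crossing.

\begin{proposition}\label{est}
If $(P,\beta)$ has a layered diagram with $f$ flips and length $s$, then
\[
\limsup_{\ell\to\infty}\frac1\ell\log g_\ell(P,\beta)\le\frac{D_nv_3}{\pi a}\,f+c_ns.
\]
\end{proposition}

\begin{proof}
Let $P'\to P$ have degree $d$, and let $c$ color $\beta'$. The diagram lifts to one for $(P',\beta')$, with $df$ flips and length $ds$. Choose generic flags at the vertices of $\Sigma$ once, and lift them.

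On the lifted surface $\Sigma'$, let $A$ be the multicurve $\alpha'$ colored by $\omega$. Let $B$ be the multicurve $\beta'\cup\gamma'$, colored by $c$ and $\omega$. A curve colored by $\omega$ acts on $\cV(\Sigma')$ as $\cD$ times the projection to the trivial color. Hence $A$ is a power of $\cD$ times the rank one projection to the vector of the handlebody $W'$. This gives
\[
\langle P',\beta';c\rangle\le\ell^{Cd}\,|\Tr_{\cV(\Sigma')}(AB)|.
\]

Since $AB$ has rank at most one, its trace is zero or an eigenvalue. Apply Proposition \ref{spec} to $\Delta_0$ on each component of $\Sigma'$, and then Lemma \ref{flip} to each flip. We obtain
\[
|\Tr(AB)|\le\|\pi(A)\|\,\|\Lambda\|\,\|\pi_f(B)\|\,\|\Lambda^{-1}\|,
\]
where $\pi_f$ is cyclic for $\Delta_f$ and $\Lambda$ is the product of the $df$ intertwiners. By Lemmas \ref{curve} and \ref{flip}, the right side is at most
\[
\ell^{Cd}\exp\Bigl(d\ell\Bigl(\frac{D_nv_3}{\pi a}f+c_ns\Bigr)\Bigr).
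\]
The constant $C$ does not depend on $P'$ or $c$.
\end{proof}

\section{Layered diagrams with few flips}\label{efficient}

This section is purely topological. We use the standard fact that PL subsets of a closed hyperbolic manifold become subcomplexes of a geodesic triangulation after an isotopy and repeated derived subdivision.

Let $X$ be obtained from finitely many geodesic tetrahedra of diameter at most $1$, by gluing all faces in pairs by isometries. Let $\Gamma$ be a subgraph of its $1$-skeleton. We assume that $X\setminus\Gamma$ is an oriented manifold on which the tetrahedra define a nonsingular hyperbolic metric, and that the exterior $H$ of $\Gamma$ is a handlebody. Let $\beta\subset\partial H$ consist of the meridians of some edges of $\Gamma$. Write $e_R$ for the number of tetrahedra within distance $R$ of $\Gamma$.

\begin{proposition}\label{few}
For every $\varepsilon>0$ there are constants $R$ and $K$, depending only on $\varepsilon$, with the following property. Every $(H,\beta)$ as above has a finite cover, of some degree $d$, with a layered diagram satisfying
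\[
f\le d\Bigl((1+\varepsilon)\frac{\Vol(X)}{v_3}+Ke_R\Bigr),\qquad s\le d\bigl(\varepsilon\Vol(X)+Ke_R\bigr).
\]
\end{proposition}

\subsection{A model manifold}

The figure-eight knot complement has volume $2v_3$. It fibers with fiber a once-punctured torus, and its monodromy is given by two flips. Cap the fiber with a cone point of high order. The resulting orbifold is hyperbolic, with volume at least $2v_3/(1+\varepsilon)$ \cite{Thu}.

Choose a characteristic manifold cover $\Sigma_Y$ of the capped fiber, of degree $\delta\ge1/\varepsilon$. By residual finiteness, we may assume that the closed triangles and quadrilaterals of the two flips lift to embedded ones. The lifted triangulation $\Delta$ has $2\delta$ triangles. The monodromy lifts, and it is given by two \emph{rounds} of $\delta$ simultaneous flips.

Let $Y$ be the mapping torus of the $m$th power of this lift, where $m$ is chosen below. Then
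\begin{equation}\label{volY}
\Vol(Y)\ge\frac{2m\delta v_3}{1+\varepsilon}.
\end{equation}
Write $Y$ as the union of $\Sigma_Y\times[0,1]$ and a slab $\Sigma_Y\times[1,2]$. Put $\Delta$ on $\Sigma_Y\times\{0\}$. On $\Sigma_Y\times\{1\}$ put the triangulation $\Delta^+$ which the slab carries to $\Delta$. Thus $\Delta^+$ is obtained from $\Delta$ by $2m$ rounds of flips. The manifold $Y$ is divided into $2\delta$ \emph{columns} $t\times[0,1]$, for $t$ a triangle of $\Delta$, and $2\delta$ \emph{prisms} $t\times[1,2]$, for $t$ a triangle of $\Delta^+$.

Choose a geodesic triangulation $\cT$ of $Y$ in which the prisms and their faces are subcomplexes. We also require this of $\sigma\times[0,1]$ for every simplex $\sigma$ of a common subdivision of the intermediate triangulations and of the second derived subdivision of $\Delta$.

For each flip, choose a bijection between the two old triangles and the two new ones. This sorts the triangles of the successive triangulations into $2\delta$ \emph{tracks}. Distinguish one track.

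Below, $C_0$ denotes absolute constants and $C(\delta)$ constants depending only on $\Sigma_Y$ and $\Delta$. The constants $K$ may depend on all of the model, including $m$. The radius $R$ is taken sufficiently large in terms of the model.

\subsection{Proof of Proposition \ref{few}}

We prove the first inequality with $1+C_0\varepsilon$ in place of $1+\varepsilon$, which suffices.

\smallskip
\noindent\textbf{Step 1. Lay the model over a finite cover.}

The universal cover of $X\setminus\Gamma$ has a developing map to $\mathbb H^3$, equivariant for a homomorphism from the free group $F=\pi_1H$ to $PSL_2(\mathbb C)$. A point of $PSL_2(\mathbb C)/\pi_1Y$ determines a position in $\mathbb H^3$ of the lift of $\cT$. Pull this triangulation back by the developing map. For almost every position, each tetrahedron is cut into at most $K$ convex cells, labelled by simplices of $\cT$. The Haar probability measure on positions is $F$-invariant.

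Fix a basis of $F$ and a fundamental set of tetrahedra. Record the labelled combinatorial type of the subdivision on the translates of this set by all words of length at most $r$. There are finitely many such \emph{patterns}. For each generator, invariance gives linear equations between their probabilities: the two induced distributions on the overlap of neighboring balls of radius $r$ agree. These equations have integer coefficients. So we can approximate the probabilities by a rational solution with the same support.

Take copies of the patterns in these proportions. For each generator, match the copies by a bijection that respects the overlaps. This produces a finite $F$-set, as in \cite{Bow}. Let $\tilde H\to H$ be the corresponding cover, $d$ its degree, and $\tilde X\to X$ the branched cover. We again write $\Gamma$ for the preimage of $\Gamma$.

The subdivisions fit together to a labelled cell structure on $\tilde X$, the \emph{overlay}. Around each copy of the fundamental set, it agrees to radius $r$ with the structure given by an actual position of $\cT$. We take $r$ large in terms of $X$ and $R$.

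A \emph{lift} of a simplex, column or prism is a subdivided copy of it in $\tilde X\setminus\Gamma$, compatible with the labels. Every cell far enough from $\Gamma$ lies in a lift of its column or prism. Such a lift is embedded, because a deck transformation preserving a lifted simplex would have finite order.

Choose a vertex of $\cT$ in the interior of each column and each prism. The expected number of its occurrences in the fundamental set is $\Vol(X)/\Vol(Y)$. We may therefore assume that each column and each prism has at most $N/2\delta$ lifts, where
\[
N=(1+\varepsilon)\,2\delta d\,\frac{\Vol(X)}{\Vol(Y)}.
\]
By \eqref{volY},
\begin{equation}\label{mN}
mN\le(1+\varepsilon)^2d\,\frac{\Vol(X)}{v_3}.
\end{equation}
Call a lift \emph{deep} if its distance from $\Gamma$ exceeds $R/2$. The lifts which are not deep lie within distance $R$ of $\Gamma$, where there are at most $Kde_R$ cells.

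\smallskip
\noindent\textbf{Step 2. A product region and its flips.}

Take the lifted columns for which all adjacent simplices of $\cT$ are lifted too. Remove small neighborhoods of the vertical edges which these columns do not completely surround. The result is a product $W_0=S\times[0,1]$, where $S$ is a compact surface immersed in $\Sigma_Y$.

The surface $S$ is made of whole and truncated triangles. Triangulate it by coning each truncated triangle from an interior point. Identify $\partial W_0$ with the double of $S$, with the doubled triangulation.

On the upper copy of $S$, perform the flips of the model round by round. A flip is performed whenever both of its triangles are present. A triangle whose partner is missing is left alone from then on. There are at most $N/2$ flips in each round, so at most $mN$ in all. Only tracks that start near $\partial S$ are interrupted. On the deep part, the last triangulation is the lift of $\Delta^+$.

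\smallskip
\noindent\textbf{Step 3. Triangles which are never flipped.}

Mark the lifts of the distinguished track, and all tracks which start in a triangle that is not deep. A triangle which is never flipped counts as a constant track. On the lower copy of $S$, mark the triangles below the marked initial triangles. Subdivide each marked triangle by adding three vertices, so that it contains a \emph{small triangle} in its interior.

Consider a flip involving marked triangles. Draw its quadrilateral as a convex polygon, with each small triangle inside both the old and the new triangle of its track. Triangulations of a planar point set which contain given edges are connected by flips that keep those edges. So we can replace this flip by at most $C_0$ flips which do not touch the small triangles. All quadrilaterals still have distinct vertices.

The distinguished track has at most $N/2\delta$ lifts, and each takes part in at most $2m$ flips. The total number of flips is therefore
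\begin{equation}\label{flips}
f\le mN(1+C_0/\delta)+Kde_R.
\end{equation}
Following the tracks moves the small triangles by an isotopy of the upper copy of $S$. We absorb this isotopy into the product structure of $W_0$. Then the first triangulation is the same on the two copies of $S$, and the last one subdivides the last triangulation of Step 2.

At the beginning and at the end, every triangle is within $2\delta$ steps of a marked triangle. Indeed, lift a path in $\Sigma_Y$ that leads to the distinguished track; if it cannot be lifted, it first meets a marked triangle. At both times, we can thus divide the triangles into trees, each with one marked triangle and at most $C(\delta)$ triangles in all. Call these trees \emph{territories}.

\smallskip
\noindent\textbf{Step 4. The handlebody and its meridians.}

Remove a disk from each small triangle of $S$, and remove the corresponding vertical tube from $W_0$. Each component of $S$ now has boundary, so the result $W_1$ is a union of handlebodies. We include the meridians of the tubes in $\gamma$.

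Take the dual graph of the initial triangulation of $S$, with half-edges to $\partial S$. Contract each territory to its hole. The remaining edges become disjoint arcs which cut the perforated surface into disks. Each arc passes through at most two territories. The doubles of these arcs bound disks which cut $W_1$ into balls. We include them in $\alpha$.

\smallskip
\noindent\textbf{Step 5. The remaining handles.}

Let $Q$ be the closure of $\tilde X\setminus W_0$. Coarsen its cell structure in two stages. First erase the overlay inside each lifted simplex of $\cT$ whose whole star is lifted. Then erase the subdivision inside each deep prism, and inside each of its faces for which all adjacent prisms are deep.

Triangulate $Q$ barycentrically. It has at most $C_0N+Kde_R$ tetrahedra. On the deep part of $\partial W_0$, this triangulation is the barycentric subdivision of the lift of $\Delta$ or $\Delta^+$. On the rest of $\partial W_0$ it comes from $\cT$, so its complexity relative to the last triangulation is at most $K$ per triangle.

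The dual decomposition builds $\tilde H$ from $W_0$. It has a $0$-handle for each tetrahedron of $Q$ and a $1$-handle for each face. It has a $2$-handle for each edge not in $\Gamma$, and a $3$-handle for each vertex not in $\Gamma$.

Let $W$ be the union of $W_1$ with the $0$- and $1$-handles. Add the belt circles of the $1$-handles to $\alpha$, and the attaching circles of the $2$-handles to $\gamma$. Each component of the lift of $\beta$ is the analogous circle for an edge in $\Gamma$. Each $1$-handle is traversed at most three times by the curves of $\beta\cup\gamma$.

In each final territory, slide all feet of $1$-handles into the small triangle, by an isotopy supported in that territory. We may keep the doubled arcs of Step 4 disjoint from these feet. Now $\partial W$ differs from $\partial W_0$ only inside the small triangles. Triangulate the new part, with distinct vertices in every triangle, and use this same triangulation at all times. The flips of Step 3 remain valid, so we have a layered diagram.

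It remains to count its length. In a territory of the deep part, the feet and arcs form one of finitely many configurations, from a list depending only on $\Sigma_Y$ and $\Delta$. In each of the at most $Kde_R$ other territories, they belong to a finite list depending on the model. On the $0$- and $1$-handles, they belong to an absolute finite list. Choosing triangulations for the items in these lists gives
\[
s\le C(\delta)N+Kde_R.
\]
The constant $C(\delta)$ does not depend on $m$. By \eqref{mN}, we can choose $m$, in terms of $\varepsilon$ alone, so that $C(\delta)N\le\varepsilon d\Vol(X)$. The bound on $f$ follows from \eqref{mN} and \eqref{flips}. \qed

\section{Proofs of the main results}\label{proofs}

Put
\[
G(P,\beta)=\limsup_{\ell\to\infty}\frac{\pi a}{\ell}\log g_\ell(P,\beta).
\]
The factors $\ell^C$ in Lemma \ref{drill} and Proposition \ref{cover} do not affect $G$. Combining Propositions \ref{cover}, \ref{est} and \ref{few} gives the following. For every $\varepsilon>0$ there are $R$ and $K$, depending only on $\varepsilon$, $n$ and $a$, such that
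\begin{equation}\label{key}
G(H,\beta)\le(D_n+\varepsilon)\Vol(X)+Ke_R
\end{equation}
for all $(X,\Gamma,\beta)$ as in Section \ref{efficient}.

\begin{theorem}\label{stable}
If $M$ is a fibered hyperbolic manifold, then $G(M)\le D_n\Vol(M)$.
\end{theorem}

\begin{proof}
Fix $\varepsilon$, and take $R$ and $K$ from \eqref{key}. Let $M_j$ be the $j$-fold cyclic cover dual to a connected fiber $E$. Proposition \ref{cover} gives $jG(M)\le G(M_j)$.

\smallskip
\noindent\textbf{The closed case.}
Choose a geodesic triangulation of $M$, with simplices of diameter at most $1$, in which $E$ and a section of the fibration are subcomplexes. Let $\Gamma_1$ be the $1$-skeleton of one copy of $E$ in $M_j$. Let $P$ be its exterior, decorated by the meridians of its edges.

The manifold $P$ is $E\times[0,1]$ with one $1$-handle for each triangle of $E$. So there is a homomorphism $\pi_1P\to\mathbb Z$ which is surjective on $\pi_1E$. Let $\hat P$ be the associated $k$-fold cyclic cover, and let $X$ be the corresponding cover of $M_j$ branched over $\Gamma_1$.

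Let $\Gamma\subset X$ consist of the preimage of $\Gamma_1$ together with one lift of the section, running across the product. Its exterior $H$ is the product of a once-holed surface with an interval, together with $1$-handles. So it is a handlebody. Decorate it by the lifted meridians and by a meridian of the added arc. Lemma \ref{drill} and Proposition \ref{cover} give
\[
jk\,G(M)\le G(H,\beta).
\]

We have $\Vol(X)=jk\Vol(M)$ and $e_R\le C(j+k)$, where $C$ depends on $M$ and $R$ but not on $j$ or $k$. Apply \eqref{key}, divide by $jk$, and let $j,k\to\infty$. This gives $G(M)\le(D_n+\varepsilon)\Vol(M)$.

\smallskip
\noindent\textbf{The cusped case.}
Cap each boundary component of $E$ with a cone point of order $k$. This fills $M$ to a fibered orbifold $O$. For large $k$ it is hyperbolic, with $\Vol(O)\le\Vol(M)$. Its singular locus is a geodesic link whose length $\lambda_k$ tends to $0$ and whose tube radius tends to infinity \cite{Thu}.

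By Selberg's lemma and residual finiteness, $O$ has a manifold cover $M'$ with injectivity radius at least $1$. Let $d_0$ be its degree. The preimage $L'\subset M'$ of the singular locus has length $d_0\lambda_k/k$.

Fix a small universal $\eta>0$. Choose points on $L'$ at spacings between $\eta$ and $1.1\eta$, and extend them to a maximal $\eta$-separated set in $M'$. The ball whose diameter is the segment between two consecutive points of $L'$ contains no other chosen point. So $L'$ lies in the $1$-skeleton of the Delaunay decomposition. Its barycentric subdivision is a geodesic triangulation with at most $C(R)\,d_0\lambda_k/k$ tetrahedra within distance $R$ of $L'$. The constant $C(R)$ depends only on $R$.

Take $j$ coprime to $d_0!$, and let $O_j$ and $X$ be the $j$-fold cyclic covers of $O$ and $M'$. Then $X\to O_j$ is a connected cover of degree $d_0$. Triangulate one fiber of $O_j$, with the cone points among the vertices. Remove from $O_j$ a neighborhood of the singular locus and of the $1$-skeleton of this fiber.

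The result $P$ is a handlebody, and $M_j$ is obtained from it by attaching $2$-handles along meridians of edges and then $3$-handles. Decorate $P$ by these meridians. Let $H\subset X$ be the preimage of $P$. It is a handlebody, the exterior of a graph $\Gamma$. Lemma \ref{drill} and Proposition \ref{cover} give
\[
jd_0\,G(M)\le G(H,\beta).
\]

Subdivide the triangulation of $X$ near the preimage of the chosen fiber, so that $\Gamma$ becomes a subcomplex after an isotopy. This adds a number of tetrahedra independent of $j$. Hence
\[
\Vol(X)\le jd_0\Vol(M),\qquad e_R\le C(R)\,jd_0\lambda_k/k+C',
\]
with $C'$ independent of $j$. Apply \eqref{key} and divide by $jd_0$. Let $j\to\infty$ and then $k\to\infty$. Again $G(M)\le(D_n+\varepsilon)\Vol(M)$.

In both cases $\varepsilon$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For fibered $M$, use Theorem \ref{stable} and $|\TV_\ell(M)|\le g_\ell(M)$.

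Suppose that $\pi_1M$ is RFRS. By \cite{Agol}, some cover $\tilde M$ in an RFRS tower is fibered. Each step of the tower is pulled back from the free abelianization of the fundamental group. It is therefore a composite of cyclic covers, each pulled back from a homomorphism to $\mathbb Z$. If $d$ is the degree of $\tilde M$, then Proposition \ref{cover} and Theorem \ref{stable} give
\[
d\,G(M)\le G(\tilde M)\le D_n\,d\,\Vol(M).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) The colored cores form an orthonormal basis of the state space of the boundary tori. So $|\TV_\ell(S^3\setminus L)|$ is $|\cD|^{-2}$ times the sum of the squared moduli of the colored invariants of $L$. Apply Theorem \ref{main}.

(2) The squared modulus of the trace of $\varphi^j$ is $|\TV_\ell(M_{\varphi^j})|$, which is at most $g_\ell(M_\varphi)^j$. Letting $j\to\infty$ with $\ell$ fixed gives $r_\ell(\varphi)^2\le g_\ell(M_\varphi)$. Apply Theorem \ref{stable}.

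(3) The same orthonormal basis shows that $|\TV_\ell(M)|=|\RT(M)|^2$ is the term of $|\TV_\ell(M\setminus L)|$ in which all colors are trivial. All terms are nonnegative. Apply Theorem \ref{main} to the exterior of $L$.
\end{proof}

\begin{remark}
The type of the Lie algebra enters only through Section \ref{skein}. For another simple Lie algebra, analogues of Lemmas \ref{curve} and \ref{flip} and of Proposition \ref{spec} would give \eqref{bound}, with $D_n$ replaced by the number of quantum dilogarithms in a flip. We do not prove these analogues here.
\end{remark}

\end{document}
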